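\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Sharp Sobolev Threshold for Unique Continuation for Operators of Laplace Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
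\maketitle

\begin{abstract}
We determine, apart from the borderline case, which H\"older continuous Sobolev classes of Riemannian metrics have the weak unique continuation property. For metrics of class $H^{s,p}$ with $s>n/p$ in dimension $n\ge3$, the property holds if $s>1+\frac{2(n-3)}{3p}$ and can fail if $s<1+\frac{2(n-3)}{3p}$. In particular, it holds for $H^s$ metrics with $s>n/2$ in every dimension, and it holds for all $W^{2,p}$ metrics with $p>n/2$ exactly when $n\le12$. The positive result covers systems with scalar principal part and with the singular lower-order terms typical of geometric operators. Its proof builds a Carleman weight scale by scale on a shrinking sequence of ellipsoids chosen according to the solution.
\end{abstract}

\section{Introduction}

Much of the theory of the Einstein constraint equations has been developed for metrics in a Sobolev space that embeds in the H\"older continuous functions. The standard choices are $W^{2,p}$ with $p>n/2$ \cite{CB,Max05} and $H^s$ with $s>n/2$ \cite{Max06}, and the same classes now appear in conformal geometry \cite{ACR}. Holst, Maxwell and Tsogtgerel \cite{HMT} proved interior regularity for the geometric elliptic operators of a metric in any Bessel potential space $H^{s,p}$ with $s\ge1$ and $s>n/p$. Here we treat the other basic local property of elliptic equations, \textbf{unique continuation}: a solution on a connected domain that vanishes on a nonempty open set vanishes identically. Unlike regularity, this property is not stable under uniformly small perturbations of the leading coefficients, so it cannot be obtained by freezing them.

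For general leading coefficients in dimension $n\ge3$, the literature is organized around their modulus of continuity:
\begin{itemize}
\item \cite{AKS,Ho63,GL}: unique continuation holds for Lipschitz coefficients, and hence for $s>1+n/p$;
\item \cite{JK,Wo,KT,CET}: singular lower-order terms are allowed if the leading coefficients are constant or Lipschitz;
\item \cite{Je}: for $\dv(a\nabla u)=0$, Lipschitz can be relaxed to log-Lipschitz, which reaches $s=1+n/p$;
\item \cite{Pl,Mi,Man}: unique continuation can fail for coefficients that are H\"older continuous of every order less than one, and hence for $s<1$.
\end{itemize}
More is known in the plane \cite{Sch} and for coefficients with special structure, such as a jump across a hypersurface \cite{LRL}. These results leave undecided the range $1\le s<1+n/p$, which is where the theory of rough metrics takes place. For example, they do not apply to $H^2$ metrics in dimension three.

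We show that the threshold lies inside this range and equals
\begin{equation}\label{eq:sstar}
s_*=1+\frac{2(n-3)}{3p}.
\end{equation}
Specifically, let $n\ge 3$, $1<p<\infty$ and $s>n/p$.
\begin{itemize}
\item If $s>s_*$, then every operator of Laplace type and class $H^{s,p}$ has the unique continuation property (Theorem \ref{thm:ucp}).
\item If $s<s_*$, then there is a metric of class $H^{s,p}$ on a ball with a smooth nonzero harmonic function that vanishes on half of the ball (Theorem \ref{thm:counter}).
\end{itemize}
The same holds in the Sobolev-Slobodeckij, Triebel-Lizorkin and Besov scales. It follows that unique continuation holds for $H^s$ metrics with $s>n/2$ in all dimensions, whereas it holds for all $W^{2,p}$ metrics with $p>n/2$ if and only if $n\le 12$ (Corollary \ref{cor:classes}). We do not treat the case $s=s_*$, strong unique continuation, or systems such as the vector Laplacian whose principal part is not scalar.

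\subsection{Operators of Laplace type}
The second-order operators considered in \cite{HMT} have the form
\begin{equation}\label{eq:nondiv}
L=a^{ij}\partial_i\partial_j+\beta^i\partial_i+\gamma,\qquad
a\in H^{s,p}_{\rm loc},\quad \beta\in H^{s-1,p}_{\rm loc},\quad \gamma\in H^{s-2,p}_{\rm loc}.
\end{equation}
We assume that $a=(a^{ij})$ is a real, symmetric, positive definite matrix, while $\beta^i$ and $\gamma$ may be matrices acting on vector-valued functions. Examples are the scalar, conformal, Hodge and Lichnerowicz Laplacians of an $H^{s,p}$ metric. The coefficient $\gamma$ need not be a function. Writing it locally as $\partial_ib_1^i+b_3$ with $b_1,b_3\in H^{s-1,p}$ puts $L$ in the divergence form of Definition \ref{def:L}.

\subsection{Origin of the exponent}
The following heuristic explains \eqref{eq:sstar}; it is made rigorous in Section \ref{s:below}. The examples of Pli\'s, Miller and Mandache use three variables. An anisotropy of size about $\ell$ oscillating on a length $\ell$ allows a solution of size $e^{Nw}$ to increase its rate of decay. When $n>3$ it is enough to install this mechanism in the $\ell$-neighborhoods of parallel three-planes a distance $d$ apart. Between the planes $w$ must be convex in a transverse direction, so it has ridges of slope about $d$ along them. The turning of $\nabla w$ across a ridge contributes about $-d^3/\ell$ to $\nabla^2w(\nabla w,\nabla w)$, which is affordable only if $d\lesssim\ell^{1/3}$. The perturbation then occupies a volume $\ell^{2(n-3)/3}$ and has $H^{s,p}$ norm about $\ell^{s_*-s}$.

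\subsection{Anisotropic localization}
The larger task is to show that nothing can do better. Given a solution $u$, we construct a weight $\phi$ such that $e^{N\phi}u$ concentrates on a small set where $\phi$ is pseudoconvex for a smoothed operator. The ingredients are:
\begin{enumerate}
\item A rescaling, in the spirit of \cite{HMT}, and a decomposition of the coefficients into pieces whose amplitudes are summable to the power $q=(n+6)/3$ (Lemma \ref{lem:decomp}).
\item A Carleman estimate with a variable amount of pseudoconvexity (Proposition \ref{prop:carleman}).
\item A choice of linear corrections to the weight that steers the concentration set away from large pieces of the coefficients (Lemmas \ref{lem:select} and \ref{lem:count}).
\item A gain of pseudoconvexity when the concentration set is very thin, obtained by tilting $\nabla\phi$ in the thin direction. This is the counterpart of $d\lesssim \ell^{1/3}$.
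\item Correctors that cancel the leading effect of a piece of the coefficients once the concentration set is two-dimensional at the scale of that piece (Lemma \ref{lem:corrector}).
\end{enumerate}
The idea of choosing a linear weight according to the solution is due to Wolff \cite{Wo}, who used it for first-order terms, and Lemma \ref{lem:select} is a variant of his measure lemma. We apply it repeatedly, and to projections of several dimensions. The correctors are Cauchy transforms along planes, a device familiar from complex geometrical optics \cite{Sun}.

\section{Coefficients Above the Threshold}\label{s:above}

This section uses only elementary Littlewood-Paley theory, John's ellipsoid theorem and the $L^2$ theory of elliptic equations. Throughout, $n\ge3$, $1<p<\infty$, $s>\max(n/p,s_*)$, and
\[
q=3+\frac{n-3}{3},\qquad \sigma=\min\Big(s-\frac np,\ s-s_*,\ \frac12\Big).
\]
Note that $3\le q\le n$ and $p(s_*-1)=n-q$. Unless stated otherwise, constants depend only on $n$ and $\sigma$. Symmetric matrices are identified with complex bilinear forms, $\langle y\rangle=(1+|y|^2)^{1/2}$, and cubes and ellipsoids are dilated about their centers. We write $\cQ_\ell$ for the half-open dyadic cubes of side $\ell$, and $x_Q$ for the center of $Q$.

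\begin{defn}\label{def:L}
An operator on an open set $\Omega\subseteq\R^n$ is of \textbf{Laplace type and class $H^{s,p}$} if
\[
Lu=\partial_i(a^{ij}\partial_ju+b_1^iu)+b_2^i\partial_iu+b_3u,
\]
where $a\in H^{s,p}_{\rm loc}(\Omega)$ is real, symmetric and positive definite, and the possibly matrix-valued coefficients $b=(b_1,b_2,b_3)$ lie in $H^{s-1,p}_{\rm loc}(\Omega)$.
\end{defn}
Since $a$ is continuous and $b\in L^n_{\rm loc}$, such an operator acts on $H^1_{\rm loc}(\Omega)$.

\subsection{Rescaling and decomposition}

\begin{lemma}\label{lem:decomp}
Suppose unique continuation fails for some operator as in Definition \ref{def:L}. Given $\epsilon>0$ and a dyadic $\ell_0<1$, there are such an operator $L$ and a solution $u\in H^1(B_1)$ of $Lu=0$ with
\begin{equation}\label{eq:support}
0\in\supp u\subseteq\{x^1\le|x|^2/8\}
\end{equation}
and with the following property. For each power of two $N>1/\ell_0$ we can write
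\[
a=a_*+\sum_\ell a_\ell,\qquad b=b_*+\sum_\ell b_\ell,\qquad |a_*-I|+|\nabla a_*|+|b_*|\le\epsilon\quad\text{on }B_1,
\]
where $\ell$ runs over the dyadic numbers in $[1/N,\ell_0]$, called \textbf{scales}. For each scale there are $\delta_Q\ge0$ with $\sum_{Q\in\cQ_\ell}\delta_Q^q\le1$ such that
\begin{align}
\ell^{|\alpha|}|\partial^\alpha a_\ell|+\ell|b_\ell|&\le\ell^\sigma\delta_Q\quad\text{on $5Q$ for $|\alpha|\le4$,}&&\text{if }\ell>1/N,\label{eq:atoms}\\
\|a_\ell\|_{L^\infty(5Q)}+\|b_\ell\|_{L^n(5Q)}&\le\ell^\sigma\delta_Q,&&\text{if }\ell=1/N.\label{eq:tail}
\end{align}
The $a_\ell$ are symmetric, and are smooth for $\ell>1/N$.
\end{lemma}
\begin{proof}
There is an open ball disjoint from $\supp u$ whose boundary meets $\supp u$. After an affine change of variables the point of contact is $0$, $a(0)=I$, and $\supp u\subseteq\{x^1\le C|x|^2\}$ near $0$. Cut off the coefficients away from $0$; in this proof constants may depend on their norms. Let $a^\ell$ and $b^\ell$ be their Littlewood-Paley pieces at frequency $1/\ell\ge1$, and for $Q\in\cQ_\ell$ set
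\[
\gamma_Q=\sum_{|\alpha|\le4}\ell^{|\alpha|}\sup_{2Q}|\partial^\alpha a^\ell|+\ell\sup_{2Q}|b^\ell|.
\]
Sobolev embedding on each cube and Bernstein's inequality give $\sum_Q\gamma_Q^p\lesssim\ell^{sp-n}$. Call $Q$ heavy if $\gamma_Q>\ell^{1+\sigma}$. Then
\[
\sum_{Q\text{ heavy}}\gamma_Q^q\lesssim\ell^{\sigma q}.
\]
For $p\le q$ this holds because $\sigma\le s-n/p$. For $p>q$ the sum is at most a constant times $\ell^{sp-n-(1+\sigma)(p-q)}=\ell^{p(s-s_*-\sigma)+\sigma q}$.

Using a partition of unity subordinate to the cubes $2Q$, let $a_\ell$ and $b_\ell$ be the parts of $a^\ell$ and $b^\ell$ carried by heavy cubes. They satisfy \eqref{eq:atoms} up to a constant factor, with $\delta_Q$ a normalized sum of $\ell^{-\sigma}\gamma_{Q'}$ over the heavy $Q'$ near $Q$. Since $\nabla(a^\ell-a_\ell)$ and $b^\ell-b_\ell$ are $O(\ell^\sigma)$, the remaining parts sum to a Lipschitz function $a_*$ and a bounded function $b_*$.

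Now replace $u$ by $u(rx)$ with $r$ small and dyadic. This gives \eqref{eq:support}, and in the new variables the right side of \eqref{eq:atoms} gains a factor $r^\sigma$. The pieces with $\ell>\ell_0$ can be moved into $a_*$ and $b_*$, adding $O(r^\sigma\ell_0^{\sigma-1})$ to $|\nabla a_*|+|b_*|$. Finally, combine the pieces with $\ell\le1/N$ into one. Since $q\le n$, the left side of \eqref{eq:tail} is at most
\[
Cr^\sigma\sum_{\ell\le1/N}\ell^\sigma\Big(\sum_{Q'\in\cQ_\ell,\ Q'\subseteq5Q}\delta_{Q'}^q\Big)^{1/q},
\]
and the $q$-th powers of these numbers sum to at most $(Cr^\sigma N^{-\sigma})^q$. All the claims follow for small $r$.
\end{proof}

\subsection{Carleman estimates}
Given a positive definite matrix field $a$ and a real function $\phi$, call $\zeta\in\mathbb C^n$ \textbf{admissible} at $x$ if $\re\zeta=\nabla\phi(x)$ and $a(\zeta,\zeta)=0$. We always write $Z=a\zeta$, and we set
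\begin{equation}\label{eq:C}
\cC[a,\phi]=\nabla^2\phi(Z,\bar Z)+\tfrac12\re\,(\partial_{\bar Z}a)(\zeta,\zeta).
\end{equation}
This equals $\Hess\phi(Z,\bar Z)$ for the metric $a^{-1}$ and is unchanged if $\zeta$ is replaced by $\bar\zeta$. Its positivity is H\"ormander's pseudoconvexity condition \cite{Ho63}.

For each $N$, fix a family of balls $B$ of radius $1/(20N)$, with centers $x_B$ and bounded overlap, such that the balls $\frac12B$ cover $\R^n$. Let $\|U\|_B=\|\nabla U\|_{L^2(B)}+N\|U\|_{L^2(B)}$, and let $H^{-1}(B)$ be the dual of $H^1_0(B)$ with the norm $\|\nabla\cdot\|_{L^2}$.

\begin{proposition}\label{prop:carleman}
There is a constant $C_0$ with the following property. Let $O$ be the open $1/N$-neighborhood of a compact set $D$. Suppose that $\tilde a$, $\phi$ and $\cK$ are smooth on $O$, that $|\tilde a-I|+|\nabla\phi-dx^1|\le1/10$, and that for some $\Gamma>0$
\begin{gather}
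|\partial^\alpha\tilde a|+|\partial^\alpha\nabla\phi|\le\Gamma(N\Gamma)^{(|\alpha|-1)/2}\quad(1\le|\alpha|\le3),\label{eq:smooth}\\
\cC[\tilde a,\phi]\ge\cK\ge C_0\Gamma^2/N\quad\text{for all admissible }\zeta,\qquad|\nabla\cK|\le N\cK.\notag
\end{gather}
Let $\tilde L=\dv(\tilde a\nabla\cdot)$. If $U\in H^1$ is supported within distance $1/(2N)$ of $D$, then
\[
\sum_B\cK(x_B)e^{2N\phi(x_B)}\|U\|_B^2\lesssim N\sum_Be^{2N\phi(x_B)}\|\tilde LU\|_{H^{-1}(B)}^2,
\]
where the sums run over the balls meeting $\supp U$.
\end{proposition}
\begin{proof}
We may assume $U$ is real and scalar. Since $\cK\le\cC\lesssim\Gamma$, we have $\Gamma\le N$ if $C_0$ is large.

First let $U\in H^2$ have compact support in $O$. Take gradients and Hessians with respect to $g=\tilde a^{-1}$ and integrate with respect to Lebesgue measure. For $v=e^{N\phi}U$ we have $e^{N\phi}\tilde LU=Sv+Av$, where
\[
Sv=\tilde Lv+N^2|\nabla\phi|^2v,\qquad Av=-2Ng(\nabla\phi,\nabla v)-N(\tilde L\phi)v.
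\]
Let $\mu=\Hess\phi(\nabla\phi,\nabla\phi)/|\nabla\phi|^2$. Integration by parts gives
\begin{align*}
2\int Sv\,Av&=4N\int\big(\Hess\phi(\nabla v,\nabla v)+N^2\mu|\nabla\phi|^2v^2\big)-N\int(\tilde L^2\phi)v^2\\
&=4N\int(\Hess\phi+\mu g)(\nabla v,\nabla v)+4N\int\mu v\,Sv-N\int(\tilde L^2\phi+2\tilde L\mu)v^2.
\end{align*}
The form $\Hess\phi+\mu g$ is $O(\Gamma)$, and it is at least $c\cK g$ on the orthogonal complement of $\nabla\phi$. The component of $\nabla v$ along $\nabla\phi$ is $O(|Av|/N+\Gamma|v|)$. Moreover $|\tilde L^2\phi|+|\tilde L\mu|\lesssim N\Gamma^2$ by \eqref{eq:smooth}. Hence
\[
\|Sv+Av\|_2^2\ge\tfrac12\|Sv\|_2^2+cN\int\cK|\nabla v|^2-C\Gamma^2\int(|\nabla v|^2+N^2v^2).
\]
Integrating $\cK v\,Sv$ by parts and using $|\nabla\cK|\le N\cK$ and $\cK\lesssim N$, we also find $N^3\int\cK v^2\lesssim N\int\cK|\nabla v|^2+\|Sv\|_2^2$. For large $C_0$ the error term is absorbed, and
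\begin{equation}\label{eq:L2carleman}
N\int\cK e^{2N\phi}(|\nabla U|^2+N^2U^2)\lesssim\int e^{2N\phi}|\tilde LU|^2.
\end{equation}

For $U$ as in the statement, take a partition of unity $\vartheta_B$ supported in the balls $\frac34B$, and cutoffs $\vartheta_B'\in C_c^\infty(B)$ equal to one near $\supp\vartheta_B$. Solve $\tilde Lz_B=\vartheta_B\tilde LU$ in $H^1_0(B)$, so that $\|z_B\|_B\lesssim\|\tilde LU\|_{H^{-1}(B)}$. Then $U'=U-\sum\vartheta'_Bz_B$ satisfies $\tilde LU'=-\sum[\tilde L,\vartheta_B']z_B$, and each term has $L^2$ norm $O(N\|z_B\|_B)$. Thus $U'\in H^2$. The result follows from \eqref{eq:L2carleman} for $U'$, since $\cK\lesssim N$ and since $\cK$ and $e^{N\phi}$ vary by bounded factors on each ball.
\end{proof}

\subsection{Localization}\label{s:local}
If $F$ is a continuous convex function on a closed cube $\cB\subset\R^d$ and $h>0$, define the convex set
\[
\partial_hF(k)=\{z\in\R^d:F(k')\ge F(k)+z\cdot(k'-k)-h\text{ for all }k'\in\cB\}.
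\]
The following lemma is proved in Appendix \ref{app:select}.

\begin{lemma}\label{lem:select}
Let $m$ be a finite measure on $\R^d$ and let $0<\rho<1$. For all $k\in\cB$ outside a set of measure $O(\rho|\cB|)$,
\[
m(\partial_hF(k))\,|\partial_hF(k)|\lesssim\rho^{-d-1}h^d\,m(\R^d)/|\cB|.
\]
The constants depend only on $d$.
\end{lemma}

Set
\[
\tau=(200n)^{-2},\qquad\eta=\sigma/40,\qquad\theta_j=e^{-j^3},\qquad h_j=\theta_{j+1}/\theta_j.
\]
We choose $\epsilon$ small, then an integer $j_0$ large, then $\ell_0$ small, all depending only on $n$ and $\sigma$. Take $L$ and $u$ from Lemma \ref{lem:decomp}. Let $J$ be a large integer, let $N$ be the power of two in $[\theta_J^{-1-\eta},2\theta_J^{-1-\eta})$, and define
\[
w(x)=N^{-1}\log\|u\|_{H^1(B(x,1/(20N)))}\in[-\infty,\infty),\qquad |x|\le1/5.
\]
For $j_0\le j\le J$ we construct a smooth function $\phi_j$, a point $x_j$ and a positive definite matrix $H_j$. They determine the sets
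\begin{align*}
S_j&=\{x:H_j(x-x_j,x-x_j)\le\theta_j\},\\
D_j&=\text{convex hull of }\{x\in S_j:(w+\phi_j)(x)\ge(w+\phi_j)(x_j)-\theta_j\}.
\end{align*}
We arrange that both sequences of sets decrease, and that
\begin{equation}\label{eq:state}
w+\phi_j\text{ attains a finite maximum over $S_j$ at $x_j$},\qquad D_j\subseteq\tfrac12S_j.
\end{equation}

Let $\Lambda_1(j)\le\dots\le\Lambda_n(j)$ be the eigenvalues of $H_j$, with orthonormal eigenvectors $e_i$. The semi-axes of $S_j$ and the corresponding slopes are
\[
r_i(j)=(\theta_j/\Lambda_i)^{1/2},\qquad\kappa_i(j)=\theta_j/r_i=\Lambda_ir_i.
\]
We also write
\[
K_j=\Lambda_1,\qquad R_j=r_1,\qquad V_d(j)=\kappa_1\cdots\kappa_d,\qquad\Xi_j=\Lambda_n\kappa_n^2=\theta_j\Lambda_n^2=\kappa_n^3/r_n.
\]
Call $j$ a \textbf{jump} if $j>j_0$ and $\Xi_j>\Xi_{j-1}$. Put $K_j^*=\max(\Lambda_2,\Xi_j)$ at a jump and $K_j^*=\Lambda_2$ otherwise. Let $\cQ_\ell(j)$ be the set of cubes in $\cQ_\ell$ that meet $D_j$. For a scale $\ell$, let $t_d=t_d(\ell)$ be the first $j$ with $r_d(j)\le\ell$, or $J$ if there is none. Thus $j_0<t_n\le t_3\le t_2\le J$. The scale is \textbf{corrected} if $t_3(\ell)<J$.

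We start from
\[
\phi_{j_0}=x^1+2(x^1)^2-\tfrac12|x|^2.
\]
By \eqref{eq:support}, $w+\phi_{j_0}\le o(1)-|x|^2/4$ as $J\to\infty$. Since $0\in\supp u$, the maximum of $w+\phi_{j_0}$ is at least $-o(1)$. So \eqref{eq:state} holds with $x_{j_0}$ a maximum point and $H_{j_0}=I/144$. The passage from $j$ to $j+1$ has three parts.

\medskip\noindent\textbf{Correction.}
Let $\ell$ be a scale with $t_3(\ell)=j$, and let $\Pi_\ell$ be the span of $e_1$ and $e_2$. Let $X$ be a point of $\{X\in\Pi_\ell:1/2\le|X|\le2\}$ nearest to $a(x_j)\nabla\phi_j(x_j)$. Choose $Y\in\Pi_\ell$ so that $Z_\ell=X+iY$ is null for $a(x_j)^{-1}$, and let $\zeta_\ell=a(x_j)^{-1}Z_\ell$. Take a cutoff $\vartheta$, smooth at scale $\ell$, that equals one on the cubes $3Q$ and is supported in the union of the cubes $5Q$, $Q\in\cQ_\ell(j)$. Define
\[
\chi_\ell(x)=-\frac1{4\pi}\re\int_{\R^2}\frac{(\vartheta\,a_\ell(\zeta_\ell,\zeta_\ell))(x-\xi_1X-\xi_2Y)}{\xi_1+i\xi_2}\,d\xi.
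\]
By the Cauchy formula,
\begin{equation}\label{eq:cancel}
\nabla^2\chi_\ell(Z_\ell,\bar Z_\ell)+\tfrac12\re\,(\partial_{\bar Z_\ell}a_\ell)(\zeta_\ell,\zeta_\ell)=0\quad\text{on }3Q,\ Q\in\cQ_\ell(j).
\end{equation}
To account for the tails of $\chi_\ell$, set
\[
\hat\delta_Q=\sum_{Q'\in\cQ_\ell(j)}\delta_{Q'}\langle(x_Q-x_{Q'})/\ell\rangle^{-2}\ge\delta_Q,\qquad Q\in\cQ_\ell(j).
\]
For any scale and any step $i$, let $\delta_Q(i)$ be $\hat\delta_Q$ if the scale is corrected and $i\ge t_3$, and $\delta_Q$ otherwise. Let $\psi_j$ be the sum of the $\chi_\ell$ with $t_3(\ell)=j$. Lemma \ref{lem:corrector}, which uses only the steps already performed, shows that
\begin{equation}\label{eq:psi}
|\psi_j|\le\tau\theta_j,\qquad|\nabla\psi_j|\le\tau\kappa_n(j).
\end{equation}

\medskip\noindent\textbf{Choice of slope.}
Write $h=h_j$ and use the coordinates $y_i=e_i\cdot(x-x_j)/r_i$, in which $S_j$ is the unit ball. On $\cB=[-\frac1{10n},\frac1{10n}]^n$ define the convex function
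\[
F(k)=\max_{|y|\le1}\big(\theta_j^{-1}(w+\phi_j+\psi_j)+2\tau|y|^2+k\cdot y\big).
\]
For nonempty $I\subseteq\{1,\dots,n\}$ let $\pr_I$ be the projection onto the directions $e_i$, $i\in I$. Let $\Sigma_I(k)\subseteq\R^I$ be the set $\partial_{2h}$ for the function obtained from $F$ by freezing the $k_i$ with $i\notin I$. For each scale let $m_\ell$ be the measure, in the $y$ variables, with mass $\delta_Q(j)^q$ at the center of each $Q\in\cQ_\ell(j)$. Apply Lemma \ref{lem:select} on each slice of $\cB$ with $\rho=|\log\ell|^{-2}$. Since $\ell_0$ is small, three quarters of $\cB$ consists of points $k$ such that
\begin{equation}\label{eq:k1}
m_\ell(\pr_I^{-1}\Sigma_I(k))\,|\Sigma_I(k)|\lesssim|\log\ell|^{2n+2}h^{|I|}m_\ell(\R^n)\quad\text{for all $\ell$ and $I$.}
\end{equation}
Let $\hat k_j=\sum_i\kappa_ik_ie_i$. The quantity $e_n\cdot a(x_j)(\nabla\phi_j(x_j)+\hat k_j)$ is affine in $k_n$ with slope at least $\kappa_n/2$. So on at least half of $\cB$,
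\begin{equation}\label{eq:k2}
|e_n\cdot a(x_j)(\nabla\phi_j(x_j)+\hat k_j)|\ge\kappa_n/(40n).
\end{equation}
Fix an interior point $k$ satisfying \eqref{eq:k1} and \eqref{eq:k2}.

\medskip\noindent\textbf{The new weight and ellipsoid.}
Let $x_{j+1}$, with coordinates $y_*$, be a point where the maximum $F(k)$ is attained. Set $\phi_{j+1}=\phi_j+\psi_j+\pi_j$, where
\[
\pi_j=\theta_j\big(k\cdot y+2\tau|y|^2-\tau|y-y_*|^2\big)-\tau^2K_j^*|x-x_{j+1}|^2.
\]
Let $T$ be the symmetric convex body of vectors $v$ whose $y$-components $y(v)=(e_i\cdot v/r_i)_i$ satisfy
\[
y(v)\in\tau^{-1}(\partial_hF(k)-\partial_hF(k)),\qquad\tau|y(v)|^2\le h,\qquad\tau^2K_j^*|v|^2\le\theta_{j+1}.
\]
By John's theorem we can choose $H_{j+1}$ so that
\begin{equation}\label{eq:john}
2T\subseteq S_{j+1}-x_{j+1}\subseteq2\sqrt n\,T.
\end{equation}

The function $w+\phi_{j+1}$ attains its maximum over $S_j$ at $x_{j+1}$. Suppose it is within $\theta_{j+1}$ of this maximum at $x\in S_j$. Then the function defining $F(k)$ is within $h$ of its maximum at $x$, and each negative term of $\pi_j$ has size at most $\theta_{j+1}$. Hence $y\in\partial_hF(k)$ and $x-x_{j+1}\in T$. Also $x\in D_j$, because the function defining $F(k)$ differs from $(w+\phi_j)/\theta_j$ by at most $1/4$. Since $h$ is small, we conclude that $S_{j+1}\subseteq S_j$, that $D_{j+1}\subseteq D_j$, that \eqref{eq:state} holds for $j+1$, and that
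\begin{equation}\label{eq:Dsub}
D_{j+1}\subseteq\partial_hF(k)\quad\text{in the $y$ variables.}
\end{equation}

\medskip
The next three lemmas give the estimates for this construction. Two kinds of small loss occur, and we write
\[
X\la_jY\ \text{ if }X\le e^{Cj^2}Y,\qquad X\la_\ell Y\ \text{ if }X\le\exp(C|\log\ell|^{2/3})Y.
\]
Since $j_0$ is large and $\ell_0$ is small, these factors are dominated by the fixed powers of $\theta_j^{-1}$ and $\ell^{-1}$ that appear below.

\begin{lemma}\label{lem:shape}
The ellipsoids have the following properties.
\begin{enumerate}
\item $H_{j+1}\gtrsim H_j+K_j^*I$. In particular, $H_i\le C^jH_j$ for $i\le j$, and $r_d(j+1)\lesssim h_j^{1/2}r_d(j)$.
\item $\kappa_n(j+1)\le\tau\kappa_n(j)$. In particular, $\kappa_n(j)\le1$ and $r_n(j)\ge\theta_j>2/N$.
\item $\Lambda_2(j)+\Xi_j\la_jK_j$ and $H_{j+1}\la_jH_j$.
\item If $d\ge2$ and $j\le t_d(\ell)$, then $\ell\la_jr_d(j)$ and $\ell\le\theta_j^{1/3}$. For such $j$, the relation $\la_j$ implies $\la_\ell$.
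\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from the second inclusion in \eqref{eq:john}. Since $\cB$ has diameter less than one, $\partial_hF(k)$ contains the ball of radius $h$ about $y_*$. The first inclusion therefore gives
\begin{equation}\label{eq:upper}
4H_{j+1}\le(\tau^2/h_j+\tau)H_j+\tau^2K_j^*I.
\end{equation}
By induction $\kappa_n(j)\le1$, so $K_j^*\le\Lambda_n(j)$, and part 2 follows.

By \eqref{eq:upper} and part 1, $\Lambda_2(j+1)\la_jK_j^*\lesssim K_{j+1}$. For $j>j_0$, let $i$ be the last jump before $j$, or $j_0$ if there is none. Since $\Xi_j=\kappa_n^4/\theta_j$,
\[
\Xi_j\la_j\Xi_{j-1}\le\Xi_i\lesssim K_{i+1}\le C^jK_j.
\]
The case $j=j_0$ is immediate. Thus $K_j^*\la_jK_j$, and \eqref{eq:upper} completes part 3. Part 4 follows from $\ell<r_d(j-1)\le C^j\theta_{j-1}^{1/2}$ and part 3, or from the choice of $\ell_0$ if $j=j_0$.
\end{proof}

The value of $q$ enters through the following lemma.

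\begin{lemma}\label{lem:count}
Let $\ell$ be a scale and let $j\le t_2(\ell)$. Put $\Lambda=\Lambda_3(\min(j,t_3))$, and let $\bar\ell$ be the least dyadic number not less than $\max(\ell,r_3(j))$. Then
\begin{equation}\label{eq:lq}
\mu_\ell(j):=\sum_{Q\in\cQ_\ell(j)}\delta_Q(j)^q\la_\ell K_j^{q-1}\Lambda\,\bar\ell^{\,q-2}R_j^2.
\end{equation}
Moreover, if $\delta_{\ell,P}(j)=\max\{\delta_Q(j):Q\in\cQ_\ell(j),\ Q\subseteq P\}$, then
\begin{equation}\label{eq:l2}
\sum_{P\in\cQ_{\bar\ell}(j)}\delta_{\ell,P}(j)^2\la_\ell\theta_j\Lambda.
\end{equation}
\end{lemma}
\begin{proof}
If $\ell$ is corrected, the cubes of $\cQ_\ell(t_3)$ lie within $C\ell$ of a disc of radius at most one, so
\begin{equation}\label{eq:schur}
\sum_{Q\in\cQ_\ell(t_3)}\langle(x-x_Q)/\ell\rangle^{-2}\lesssim|\log\ell|\quad\text{for all }x.
\end{equation}
By Schur's test, replacing $\delta_Q$ by $\hat\delta_Q$ multiplies $\mu_\ell$ by at most $C|\log\ell|^q$. Apart from this, $\mu_\ell$ does not increase.

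We claim that for $d\ge2$,
\begin{equation}\label{eq:chain}
\frac{\mu_\ell(j)}{V_d(j)}\la_\ell\frac{\mu_\ell(i)}{V_d(i)}\qquad\text{if }i\le j\le t_d(\ell).
\end{equation}
Consider a step from $i$ to $i+1$ with $\ell\le h_ir_d(i+1)$, and use primes for quantities at $i+1$. By the Cauchy-Binet formula there is an $I$ with $|I|=d$ and $|\pr_IS'|\gtrsim r_1'\cdots r_d'$. The semi-axes of $\pr_IS'$ are at most $r_1',\dots,r_d'$, so the smallest is comparable to $r_d'$. Lemma \ref{lem:shape}(1) then gives $r_\nu\gtrsim h_i^{-1/2}r_d'$ for $\nu\in I$. Hence, in the $y$ variables, each cube of side $\ell$ projects to a set of diameter at most $h_i$. By \eqref{eq:Dsub}, the center of each $Q\in\cQ_\ell(i+1)$ projects into $\Sigma_I(k)$. By \eqref{eq:john} and the convexity of $\Sigma_I(k)\supseteq\pr_I\partial_hF(k)$,
\[
r_1'\cdots r_d'\lesssim|\Sigma_I(k)|\prod_{\nu\in I}r_\nu\le|\Sigma_I(k)|\,r_1\cdots r_d.
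\]
So by \eqref{eq:k1}, this step multiplies $\mu_\ell/V_d$ by at most $C|\log\ell|^C$. By Lemma \ref{lem:shape}(1), every step before $j$ except the last four satisfies the condition on $\ell$. Each of the last four costs at most $e^{Cj^2}$. Since $j^3\le3|\log\ell|$, this proves \eqref{eq:chain}.

We have $\mu_\ell(j_0)\le1\la_\ell V_n(j_0)$ because $\ell_0$ is small. Lemma \ref{lem:shape}(3) says that $\kappa_n^3\la_jK_jr_n$. So for $j\le t_n$, \eqref{eq:chain} with $d=n$ gives
\[
\mu_\ell(j)\la_\ell V_3\,\kappa_n^{n-3}\la_\ell V_3\,(K_jr_n)^{q-3}.
\]
For $t_n<j\le t_3$ we continue from $t_n$ with $d=3$, using $r_n(t_n)\le\ell$. In both cases
\[
\mu_\ell(j)\la_\ell(K_j\bar\ell)^{q-3}\Lambda\bar\ell\,V_2(j).
\]
For $t_3<j\le t_2$ the same bound follows by continuing from $t_3$ with $d=2$. Since $V_2(j)\la_j\kappa_1^2=K_j^2R_j^2$, we obtain \eqref{eq:lq}.

The number of cubes in $\cQ_{\bar\ell}(j)$ is $\la_\ell(R_j/\bar\ell)^2$. By H\"older's inequality the left side of \eqref{eq:l2} is $\la_\ell R_j^2K_j^2(\Lambda/K_j)^{2/q}$. As $K_jR_j^2=\theta_j$, this proves \eqref{eq:l2} when $K_j\le\Lambda$, and in particular when $j\le t_3$. For a corrected scale, the case $j=t_3$ gives
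\begin{equation}\label{eq:sup}
\hat\delta_Q\la_\ell\Lambda\ell.
\end{equation}
If $K_j>\Lambda$, then $j>t_3$, and by \eqref{eq:sup} the left side of \eqref{eq:l2} is $\la_\ell R_j^2\Lambda^2\le\theta_j\Lambda$.
\end{proof}

From now on $\Lambda^\ell=\Lambda_3(t_3(\ell))$. For a corrected scale, $\parallel$ and $\perp$ denote components along and orthogonal to $\Pi_\ell$.

\begin{lemma}\label{lem:corrector}
If $\ell$ is corrected, then
\begin{align}
|\partial^\alpha\chi_\ell|&\la_\ell\ell^\sigma\Lambda^\ell\ell^{2-|\alpha|}&&\text{for }|\alpha|\le4,\label{eq:chi1}\\
|\nabla a_\ell|+|\nabla\nabla^\parallel\chi_\ell|&\lesssim\ell^{\sigma-1}\hat\delta_Q&&\text{on }3Q,\ Q\in\cQ_\ell(t_3).\label{eq:chi2}
\end{align}
Consequently \eqref{eq:psi} holds.
\end{lemma}
\begin{proof}
Split $\vartheta a_\ell$ into pieces supported in the cubes $5Q$, and let $\chi_Q$ be the corresponding part of $\chi_\ell$. It is supported within $C\ell$ of $x_Q+\Pi_\ell$. Derivatives can be placed on the data, and away from $5Q$ a derivative along $\Pi_\ell$ can be placed on the kernel instead. By \eqref{eq:atoms},
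\[
|\partial^\alpha\chi_Q|\lesssim\frac{\ell^{\sigma+1-|\alpha|}\delta_Q}{\langle(x-x_Q)/\ell\rangle},\qquad|\nabla\nabla^\parallel\chi_Q|\lesssim\frac{\ell^{\sigma-1}\delta_Q}{\langle(x-x_Q)/\ell\rangle^2}.
\]
The second bound gives \eqref{eq:chi2}. The first gives \eqref{eq:chi1} by the Cauchy-Schwarz inequality, \eqref{eq:l2} and \eqref{eq:schur}. Since $\theta_{t_3}\le\Lambda^\ell\ell^2\la_\ell\theta_{t_3}$ and $\ell\ge r_n(t_3)$, summing over $\ell\le\ell_0$ gives \eqref{eq:psi}.
\end{proof}

\subsection{Pseudoconvexity}
Let $\tilde a_*$ be a mollification of $a_*$ at scale $N^{-1/2}$, and set
\[
\tilde a=\tilde a_*+\sum_{\ell\text{ corrected}}a_\ell.
\]
The scales with $t_2(\ell)=J$ are controlled on $D_J$ only on average, so we add convexity where they are large. For such a scale take $\bar\ell$ from Lemma \ref{lem:count} with $j=J$, and for $P\in\cQ_{\bar\ell}(J)$ let
\[
\rho_{\ell,P}=\ell^{\sigma/2}N\theta_J\,\frac{\delta_{\ell,P}(J)^2}{\Lambda^\ell\bar\ell^2}.
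\]
Summing over these $\ell$ and $P$, define
\[
\psi_J=\sum\rho_{\ell,P}\,\bar\ell^2\Big\langle\frac{x-x_P}{\bar\ell}\Big\rangle^\eta,\qquad
\cK=1+\sum_{j<J}K_j+\sum\rho_{\ell,P}\Big\langle\frac{x-x_P}{\bar\ell}\Big\rangle^{\eta-2},\qquad
\phi=\phi_J+\psi_J.
\]
By \eqref{eq:l2}, $\sum_P\rho_{\ell,P}\bar\ell^2\la_\ell\ell^{\sigma/2}\theta_J^{1-\eta}$. Since $\ell\le\theta_J^{1/3}$ and $\bar\ell\ge r_n(J)\ge\theta_J$, our choice of $\eta$ gives
\begin{equation}\label{eq:psiJ}
|\partial^\alpha\psi_J|\le\theta_J^{1+\eta}r_n(J)^{-|\alpha|}\quad\text{on $S_J$ for $|\alpha|\le4$},\qquad|\nabla\cK|\le N\cK.
\end{equation}
If $t_2(\ell)<J$, then \eqref{eq:l2} at $j=t_2$ and Lemma \ref{lem:shape}(3) give
\begin{equation}\label{eq:frozen}
\hat\delta_Q^2\la_\ell\ell^2\Lambda^\ell K_{t_2}\qquad\text{for }Q\in\cQ_\ell(t_2).
\end{equation}
If $\ell$ is not corrected, then $\Lambda^\ell\bar\ell^2\la_\ell\theta_J$. It follows that on $3Q$, for every scale and every $Q\in\cQ_\ell(J)$,
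\begin{equation}\label{eq:Kdom}
\frac{\hat\delta_Q^2}{\Lambda^\ell\ell^2}\la_\ell\ell^{-\sigma/2}\cK\ \text{ if $\ell$ is corrected},\qquad N\delta_Q^2\la_\ell\ell^{-\sigma/2}\cK\ \text{ otherwise.}
\end{equation}

Let $O_j$ be the open $1/N$-neighborhood of $D_j$. It is a convex subset of $S_j$. The next lemma shows that the values frozen at step $j$ remain accurate on the final set $O_J$.

\begin{lemma}\label{lem:osc}
For $j_0<j<J$ and $x\in O_J$,
\[
|\tilde a(x)-a(x_j)|+|\nabla\phi(x)-\nabla\phi_j(x_j)-\hat k_j|\le8\tau\kappa_n(j)+\omega_j,\qquad\omega_j=C^j(\theta_j\Lambda_n(j-1))^{1/2}.
\]
\end{lemma}
\begin{proof}
Differentiating $\pi_i$ and using \eqref{eq:john} gives $|\nabla\pi_i-\hat k_i|\le5\tau\kappa_n(i)$ on $S_{i+1}$, while $|\hat k_i|\le\kappa_n(i)/10$. By \eqref{eq:psi}, \eqref{eq:psiJ} and Lemma \ref{lem:shape}(2),
\begin{equation}\label{eq:future}
|\nabla\phi-\nabla\phi_j-\hat k_j|\le8\tau\kappa_n(j)\quad\text{on }S_J,\qquad j_0\le j<J.
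\end{equation}
It remains to bound $|a-\tilde a|$, and the oscillations of $a$ and $\nabla\phi_j$ on $O_j$, by $\omega_j$. We allow the constant in $\omega_j$ to grow. Consider a segment in $O_j$ with displacement $v$, so that $H_j(v,v)\le4\theta_j$.

The terms $a_*$, $\tilde a_*$ and $\nabla\phi_{j_0}$ contribute $O(R_j+N^{-1/2})\le\omega_j$. For $i<j$ we have
\begin{equation}\label{eq:hesspi}
\nabla^2\pi_i=2\tau H_i-2\tau^2K_i^*I,
\end{equation}
so $|\nabla^2\pi_i\,v|^2\lesssim\Lambda_n(i)(H_i+K_i^*I)(v,v)\le\omega_j^2$. If $j\le t_3(\ell)$, then \eqref{eq:l2} and Lemma \ref{lem:shape}(3) give $|a_\ell|\la_\ell\ell^\sigma\omega_j$ on $O_j$. This includes all scales that are not corrected.

Now let $t_3(\ell)<j$ and write $\Lambda=\Lambda^\ell$. Let $M$ be the integral along the segment of $\ell^{-1}\max\{\hat\delta_Q:Q\in\cQ_\ell(j),\ x\in3Q\}$. By Lemma \ref{lem:corrector}, the change in $a_\ell$ and $\nabla\chi_\ell$ along the segment is $\la_\ell\ell^\sigma(M+\Lambda|v^\perp|)$. Since $\Lambda|v^\perp|^2\le H_{t_3}(v,v)\le C^j\theta_j$, we have $\Lambda|v^\perp|\le\omega_j$. If $j>t_2$, then \eqref{eq:frozen} gives $M\la_\ell R_j(\Lambda K_{t_2})^{1/2}\le\omega_j$. If $j\le t_2$, the segment meets $\la_\ell R_j/\ell$ of the cubes $3Q$. By H\"older's inequality, \eqref{eq:lq} and $\ell\ge(\theta_j/\Lambda)^{1/2}$,
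\[
M^q\la_\ell(R_j/\ell)^{q-1}K_j^{q-1}\Lambda\ell^{q-2}R_j^2=\kappa_1(j)^{q-3}\,\frac{\theta_j^2\Lambda}{\ell}\le\kappa_1(j)^{q-3}(\theta_j\Lambda)^{3/2}\la_\ell\omega_j^q.
\]
So each scale contributes at most $\ell^{\sigma/2}\omega_j$, and we sum over $\ell$.
\end{proof}

\begin{proposition}\label{prop:pseudo}
There is a constant $c>0$, depending only on $n$ and $\sigma$, such that $\tilde a$, $\phi$ and $c\cK$ satisfy the hypotheses of Proposition \ref{prop:carleman} with $D=D_J$ when $J$ is large.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:decomp} and \eqref{eq:future} with $j=j_0$, our choices of $\epsilon$, $j_0$ and $\ell_0$ make $\tilde a-I$ and $\nabla\phi-dx^1$ as small as we wish on $O_J$. Let $\zeta$ be admissible at $x\in O_J$. Then $\re Z$ is close to the first coordinate vector, and $\re Z$, $\im Z$ are nearly orthonormal. In particular,
\begin{equation}\label{eq:Z}
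\tfrac32\le|Z|^2\le3,\qquad\nabla^2\phi_{j_0}(Z,\bar Z)\ge1,\qquad|Z\cdot e|^2\le\big(\tfrac12+\tfrac\eta8\big)|Z|^2
\end{equation}
for every real unit vector $e$. We estimate the contributions to \eqref{eq:C} in turn.

First consider $\pi_j$. By \eqref{eq:Z}, $H_j(Z,\bar Z)\ge\Lambda_2(j)/2$. If $j$ is a jump, then $\Lambda_n(j-1)<h_{j-1}^{1/2}\Lambda_n(j)$, and hence $\omega_j\le C^jh_{j-1}^{1/4}\kappa_n(j)\le\tau\kappa_n(j)$. Lemma \ref{lem:osc} and \eqref{eq:k2} then give $|e_n\cdot\re Z|\ge\kappa_n(j)/(80n)$. Thus $H_j(Z,\bar Z)\ge(80n)^{-2}K_j^*$ for every $j<J$. By \eqref{eq:hesspi} and the choice of $\tau$,
\[
\nabla^2\pi_j(Z,\bar Z)\ge\tau H_j(Z,\bar Z).
\]
Next, \eqref{eq:Z} gives
\[
\nabla^2\langle y\rangle^\eta(Z,\bar Z)=\eta\langle y\rangle^{\eta-2}\Big(|Z|^2-(2-\eta)\frac{|y\cdot Z|^2}{\langle y\rangle^2}\Big)\ge\frac{\eta^2}4\langle y\rangle^{\eta-2}.
\]
The term $\tilde a_*$ contributes $O(\epsilon)$. So $\phi_{j_0}$, the $\pi_j$, $\psi_J$ and $\tilde a_*$ together contribute at least a constant times
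\[
\mathcal M=\cK(x)+\sum_{j<J}H_j(Z,\bar Z).
\]

What remains is the sum over the corrected scales of
\[
\cC_\ell=\nabla^2\chi_\ell(Z,\bar Z)+\tfrac12\re\,(\partial_{\bar Z}a_\ell)(\zeta,\zeta).
\]
Fix $\ell$, let $t=t_3(\ell)$ and $\Lambda=\Lambda^\ell$, and put
\[
\beta=|Z^\perp|+|\tilde a(x)-a(x_t)|+|\nabla\phi(x)-\nabla\phi_t(x_t)|.
\]
Lemmas \ref{lem:osc} and \ref{lem:shape}(3) give $\Lambda\beta^2\la_\ell H_t(Z,\bar Z)+\Xi_t\la_\ell\mathcal M$.

We claim that $|Z-Z_\ell|+|\zeta-\zeta_\ell|\lesssim\beta$, after conjugating $\zeta$ if necessary. We may assume $\beta$ is small. Write $Z^\parallel=\lambda Z_\ell+\lambda'\bar Z_\ell$. Since $Z^\parallel$ is null for $a(x_t)^{-1}$ up to $O(\beta)$, we have $|\lambda\lambda'|\lesssim\beta$. After conjugating, $|\lambda'|\lesssim\beta$. By the choice of $X=\re Z_\ell$ we have $|\re Z-X|\lesssim\beta$, so $|\re((\lambda-1)Z_\ell)|\lesssim\beta$. Hence $|\lambda-1|\lesssim\beta$, which proves the claim.

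Choose $Q\in\cQ_\ell(J)$ with $x\in3Q$. Subtract \eqref{eq:cancel} from $\cC_\ell$ and use Lemma \ref{lem:corrector} and \eqref{eq:Kdom} to find
\[
|\cC_\ell|\la_\ell\ell^\sigma\Big(\beta\frac{\hat\delta_Q}\ell+\Lambda\beta^2\Big)\lesssim\ell^\sigma\Big(\frac{\hat\delta_Q^2}{\Lambda\ell^2}+\Lambda\beta^2\Big)\la_\ell\ell^{\sigma/2}\mathcal M.
\]
The sum over $\ell$ is at most $\ell_0^{\sigma/4}\mathcal M$. Therefore $\cC[\tilde a,\phi]\ge c\cK$.

Finally, let $\Gamma=e^{CJ^2}\Lambda_n(J)$ with $C$ large. Then $\Gamma\ge1$ and $(N\Gamma)^{1/2}\ge1/r_n(J)$. Every corrected scale is at least $r_n(J)$, so \eqref{eq:smooth} follows from \eqref{eq:atoms}, \eqref{eq:sup}, \eqref{eq:chi1}, \eqref{eq:psiJ} and \eqref{eq:hesspi}. By Lemma \ref{lem:shape}(3),
\[
\Gamma^2/N\la_J\Xi_J/(N\theta_J)\la_J\theta_J^\eta K_{J-1}\le\theta_J^\eta\cK.
\]
Hence $C_0\Gamma^2/N\le c\cK$ for large $J$.
\end{proof}

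\subsection{Unique continuation}

\begin{theorem}\label{thm:ucp}
Let $n\ge3$, $1<p<\infty$, $s>n/p$ and $s>1+\frac{2(n-3)}{3p}$. Let $L$ be of Laplace type and class $H^{s,p}$ on a connected open set $\Omega\subseteq\R^n$. If $u\in H^1_{\rm loc}(\Omega)$ solves $Lu=0$ and vanishes on a nonempty open set, then $u=0$.
\end{theorem}
\begin{proof}
Suppose not, and carry out the construction above. Let $\vartheta$ be a cutoff, smooth at scale $1/N$, that equals one within distance $1/(4N)$ of $D_J$ and is supported within distance $1/(2N)$. Put $U=\vartheta u$. If $B$ meets $\supp U$, then H\"older's and Sobolev's inequalities give
\[
\|(\tilde L-L)U\|_{H^{-1}(B)}\lesssim E_B\|U\|_B,\qquad E_B=\|a-\tilde a\|_{L^\infty(B)}+\|b\|_{L^n(B)}.
\]
For each scale, $B\subseteq3Q_\ell$ for some $Q_\ell\in\cQ_\ell(J)$. By \eqref{eq:atoms} and \eqref{eq:tail}, followed by \eqref{eq:Kdom} and $\Lambda^\ell\le N$,
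\[
E_B\lesssim\frac\epsilon{N^{1/2}}+\sum_{\ell\text{ corrected}}\frac{\ell^\sigma\delta_{Q_\ell}}{N\ell}+\sum_{\text{other }\ell}\ell^\sigma\delta_{Q_\ell}\lesssim(\epsilon+\ell_0^{\sigma/2})\Big(\frac{\cK(x_B)}N\Big)^{1/2}.
\]
So in Proposition \ref{prop:carleman} the term $(\tilde L-L)U$ can be absorbed on the left. Since $\cK\ge1$,
\begin{equation}\label{eq:final}
\sum_Be^{2N\phi(x_B)}\|U\|_B^2\lesssim N\sum_Be^{2N\phi(x_B)}\|[L,\vartheta]u\|_{H^{-1}(B)}^2.
\end{equation}
Let $M=(w+\phi_J)(x_J)$. The balls near $x_J$ show that the left side is at least $ce^{2NM}$. On the right there are $O(N^n)$ nonzero terms. Each has $x_B\in S_J\setminus D_J$ and $\|[L,\vartheta]u\|_{H^{-1}(B)}\lesssim N^2e^{Nw(x_B)}$. By \eqref{eq:psiJ} and the definition of $D_J$, $(w+\phi)(x_B)\le M-\theta_J/2$. Thus \eqref{eq:final} gives
\[
1\lesssim N^{n+5}e^{-N\theta_J}.
\]
This is false for large $J$, because $N\theta_J\ge N^{\eta/(1+\eta)}$.
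\end{proof}

For operators written as in \eqref{eq:nondiv}, the interior regularity theorem of \cite[Section 2]{HMT} shows that every solution in $H^{2-s,p/(p-1)}_{\rm loc}$ lies in $H^1_{\rm loc}$. Theorem \ref{thm:ucp} therefore applies to these solutions too.

\section{Coefficients Below the Threshold}\label{s:below}

We now fix $1<p<\infty$, $0\le s<s_*$ and $0<\alpha_0<1$, and construct a counterexample. We first find coefficients $a$ and a function $w$, tending to $-\infty$ at a hyperplane, such that $\cC[a,w]$ is positive at each point for \emph{some} admissible $\zeta$. We then superpose approximate solutions of size $e^w$ and absorb the error into the coefficients. The first step localizes a rotating version of the mechanism in \cite{Pl,Mi,Man}. The second follows the general plan of the nonuniqueness constructions in \cite{Ho75,Al}, with random coefficients used to control the critical points.

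\subsection{The model coefficients}
Choose an integer $m\ge1$ with
\begin{equation}\label{eq:m}
3m(s_*-s)>1+(n-3)/p,\qquad3m(1-\alpha_0)>1,
\end{equation}
and set $A=303m-1$ and $E=A+3$. Constants in this section may depend on all these parameters. We use coordinates $(t,x,z)$ on $\R\times\mathbb T^2\times\mathbb T^{n-3}$, where $\mathbb T=\R/\mathbb Z$, and work where $t$ is below a small positive constant.

For large $i$ let
\[
T_i=2^{-i},\qquad\ell_i=T_i^{3m},\qquad d_i=T_i^{m+1},
\]
and let $\vartheta_i(t)$ be a dyadic partition of unity with $\supp\vartheta_i\subset(T_i/2,2T_i)$. Fix $\beta\in C_c^\infty(-1,1)$ with integral one, and let $\varphi_i$ be the $d_i$-periodic function of mean zero with
\[
\varphi_i''(r)=1-\frac{d_i}{\ell_i}\sum_{k\in\mathbb Z}\beta\Big(\frac{r-kd_i}{\ell_i}\Big).
\]
Then $|\varphi_i|\lesssim d_i^2$ and $|\varphi_i^{(k+1)}|\lesssim_kd_i\ell_i^{-k}$ for $k\ge0$. Let $0\le\rho_i(z)\le1$ be a cutoff, smooth at scale $\ell_i$, that equals one if every $z_\nu$ is within $\ell_{i-1}$ of $d_{i+1}\mathbb Z$ and vanishes unless every $z_\nu$ is within $2\ell_{i-1}$ of this lattice. If $n=3$, take $\rho_i=1$. Set
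\[
\rho=\sum_i\vartheta_i(t)\rho_i(z),\qquad\mathcal R(\omega)=\begin{pmatrix}\cos\omega&\sin\omega\\\sin\omega&-\cos\omega\end{pmatrix}.
\]
For $t>0$ define
\[
h=Et^{3m-1}\rho\,\mathcal R(t^{1-3m}),\qquad\psi=t+\frac Et\sum_{i,\nu}\vartheta_i(t)\varphi_i(z_\nu),\qquad w=-\psi^{-A},
\]
and let $h=0$ for $t\le0$. The model coefficients are $a=\operatorname{diag}(1,I_2+h,I_{n-3})$.

\begin{lemma}\label{lem:model}
The matrix $a$ is locally in $H^{s,p}\cap C^{0,\alpha_0}$. At every point with $t>0$ small there is an admissible $\zeta$ with $\cC[a,w]\ge|\nabla w|^3/t$.
\end{lemma}
\begin{proof}
The part $h_i$ of $h$ carrying the factor $\vartheta_i\rho_i$ satisfies $|\partial^\alpha h_i|\lesssim T_i^{-1}\ell_i^{1-|\alpha|}$, and its support has measure $O((\ell_i/d_i)^{n-3})$. Interpolation between integer orders gives
\[
\|h_i\|_{H^{s,p}}\lesssim T_i^{3m(s_*-s)-1-(n-3)/p},\qquad\|h_i\|_{C^{0,\alpha_0}}\lesssim T_i^{3m(1-\alpha_0)-1}.
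\]
Both are summable by \eqref{eq:m}.

We have $\psi/t\to1$ and $\psi_t\to1$ as $t\to0$. Moreover $\psi_z=O(t^m)$, $\psi_{zz}=O(t^{-2m})$, and $\psi_{tt}$ and $\psi_{tz}$ are bounded. Hence
\begin{equation}\label{eq:ridge}
\nabla^2\psi(\nabla\psi,\nabla\psi)=O(1).
\end{equation}
We look for $\zeta=\nabla\psi+i\xi$, admissible for $\psi$, with $\cC[a,\psi]\ge(E-o(1))/t$.

Suppose first that for some $\nu$ we have $\operatorname{dist}(z_\nu,d_i\mathbb Z)\ge\ell_i$ for every $i$ with $\vartheta_i(t)\ne0$. Then $\psi_{z_\nu z_\nu}=E/t$. Take $\xi$ to be the multiple of $\psi_t\,dz_\nu-\psi_{z_\nu}dt$ of length $|\nabla\psi|$. The second term in \eqref{eq:C} vanishes, because $\zeta$ has no $dx$ components. By \eqref{eq:ridge} the first is $(E+o(1))/t$.

Otherwise $\rho=1$ at the point, since the lattices are nested and the indices with $\vartheta_i(t)\ne0$ differ by at most one. As $\rho\le1$, also $\nabla\rho=0$ there. The matrix $\mathcal R'(t^{1-3m})$ has eigenvalues $\pm1$. Take $\xi$ in the $x$-plane to be an eigenvector for $+1$ with $a(\xi,\xi)=|\nabla\psi|^2$. Then
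\[
\cC[a,\psi]=O(1)-\tfrac12\psi_t\,(\partial_th)(\xi,\xi)=\frac{E(3m-1)+o(1)}{2t}\ge\frac{E-o(1)}t.
\]

In either case $A\psi^{-A-1}\zeta$ is admissible for $w$, and
\[
\cC[a,w]=(A\psi^{-A-1})^3\Big(\cC[a,\psi]-\frac{A+1}\psi|\nabla\psi|^4\Big)\ge\frac{2-o(1)}t|\nabla w|^3.\qedhere
\]
\end{proof}

\subsection{Exact solutions}
We need a uniform version of H\"ormander's construction of approximate solutions \cite{Ho60}. It is proved in Appendix \ref{app:beam}.

\begin{lemma}\label{lem:beam}
Let $a$ and $W$ range over bounded subsets of $C^\infty(B_1)$, with $a$ uniformly positive definite, $W(0)=0$ and $|\nabla W(0)|$ bounded below. Let $\ell$ be small and $\lambda=\ell^{-100}$. If $\zeta$ is admissible at $0$ and $\cC[a,W]\ge\ell/2$ there, then there is a $U\in C_c^\infty(B_1;\mathbb C)$ such that, for all $\alpha$ and $M$,
\[
|\partial^\alpha U|\lesssim_\alpha\lambda^{|\alpha|}e^{\lambda W},\qquad|\partial^\alpha\dv(a\nabla U)|\lesssim_{\alpha,M}\lambda^{-M}e^{\lambda W},
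\]
and such that $\nabla U=\lambda e^{\lambda W}(\zeta+O(1/\lambda))$ for $|y|\le\lambda^{-2}$.
\end{lemma}

\begin{theorem}\label{thm:counter}
Let $n\ge3$, $1<p<\infty$, $0\le s<1+\frac{2(n-3)}{3p}$ and $0<\alpha_0<1$. There are a Riemannian metric $g\in H^{s,p}\cap C^{0,\alpha_0}$ on the unit ball of $\R^n$ and a smooth function $u\not\equiv0$ such that $\Delta_gu=0$, while $g$ is Euclidean and $u=0$ on $\{x^1\le0\}$.
\end{theorem}
\begin{proof}
Call a smooth function on $\{t>0\}$ \textbf{tempered} if each of its derivatives is $O(t^{-C}e^w)$ for some $C$, and \textbf{negligible} if each is $O(t^Me^w)$ for every $M$. Let $L=\dv(a\nabla\cdot)$, with $a$ and $w$ from Lemma \ref{lem:model}.

\emph{Approximate solutions.} Near a point $X_0$ with $t=T$, put $\ell=T^{3m}$ and $\lambda=\ell T^{-A-1}=\ell^{-100}$. The functions $a(X_0+\ell y)$ and
\[
W(y)=\lambda^{-1}\big(w(X_0+\ell y)-w(X_0)\big)
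\]
satisfy the hypotheses of Lemma \ref{lem:beam} uniformly in $X_0$. By Lemma \ref{lem:model}, in the $y$ variables there is an admissible $\zeta$ with $\cC\gtrsim\ell/T$, so $\cC\ge\ell$. Rotating $\im\zeta$ by a small multiple of $\ell$ in each of the $n-2$ available directions, we obtain admissible $\zeta^1=\zeta,\zeta^2,\dots,\zeta^{n-1}$ with $\cC\ge\ell/2$. The matrix with columns $\re\zeta^1,\im\zeta^1,\dots,\im\zeta^{n-1}$ has smallest singular value at least $c\ell$. Let $U^1,\dots,U^{n-1}$ be the functions given by Lemma \ref{lem:beam}, multiplied by $e^{w(X_0)}$.

Choose centers $X_0$ so that the balls $|y|\le\lambda^{-2}$ cover the region of small positive $t$, using $O(T^{-C})$ centers in each dyadic layer $T\le t\le2T$. Let $u_0$ be the sum of all the functions $\re U^k$ and $\im U^k$, with independent random coefficients uniformly distributed in $[0,1]$. Then $u_0$ is tempered and $f=Lu_0$ is negligible, uniformly in the coefficients.

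\emph{Critical points.} Let $G=e^{-w}\nabla u_0$, so that $|\nabla G|\le t^{-C}$. At any point, conditioning on all but the $n$ coefficients of $\re U^1,\im U^1,\dots,\im U^{n-1}$ for a nearby center shows that
\[
\operatorname{Prob}(|G|\le r)\le t^{-C}r^n.
\]
For an integer $M_0$ to be chosen, let $\mathcal Z=\{|G|\le t^{M_0}\}$, and divide the layer $T\le t\le2T$ into cubes of side $T^{M_0}$. If a cube meets $\mathcal Z$, then $|G|\le T^{M_0-C}$ at its center. So the expected number of such cubes is at most $T^{-C}$ for small $T$, with $C$ independent of $M_0$. By Markov's inequality and the Borel-Cantelli lemma, we can fix the coefficients so that the number is at most $T^{-C-1}$ for all small dyadic $T$.

Take $M_0=C+A+4$. Then the $T^{M_0}$-neighborhood of the part of $\mathcal Z$ in this layer projects onto each coordinate axis in a set of measure $O(T^{A+3})$. Cutting first in $t$, and then cutting each slab in the other coordinates, we can therefore partition the region of small positive $t$ into boxes $P$ with sides comparable to $t^{A+2}$ whose faces have distance at least $ct^{M_0}$ from $\mathcal Z$. Let $\chi_P$ be a cutoff, smooth at scale $t^{M_0}$, that is supported in the interior of $P$ and equals one near $\mathcal Z\cap P$.

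\emph{Removing the error.} Since $w$ increases with $t$, the vector field $F=(\int_0^tf\,dt')\,\partial_t$ is negligible, and $\dv F=f$. Let $B_P$ be the ball concentric with $P$ whose radius is the diameter of $P$. On this ball $w$ has bounded oscillation. Solve $Lv_P=f$ on $B_P$ with zero boundary values; by Schauder estimates $v_P$ is negligible, uniformly in $P$. The field $F-a\nabla v_P$ is divergence free on $B_P$, so the Poincar\'e homotopy formula writes it as $\dv\Omega_P$ with $\Omega_P$ a negligible antisymmetric matrix. Set
\[
u=u_0-\sum_P\chi_Pv_P,\qquad F'=F-\sum_P\big(a\nabla(\chi_Pv_P)+\dv(\chi_P\Omega_P)\big).
\]
Then $Lu=\dv F'$. The field $F'$ is negligible and vanishes near $\mathcal Z$, and $|\nabla u|\ge\frac12t^{M_0}e^w$ outside $\mathcal Z$. Hence
\[
a'=\frac{F'\otimes\nabla u+\nabla u\otimes F'-(F'\cdot\nabla u)I}{|\nabla u|^2},
\]
taken to be zero near $\mathcal Z$, is a smooth symmetric matrix all of whose derivatives are $O(t^M)$ for every $M$. It satisfies $a'\nabla u=F'$.

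Extended by zero to $t\le0$, both $u$ and $a'$ are smooth, and $\dv((a-a')\nabla u)=0$. The gradient of $u$ does not vanish on the faces of the boxes, so $0\in\supp u$. Finally, let
\[
g=\det(a-a')^{1/(n-2)}(a-a')^{-1},
\]
so that $\sqrt{\det g}\,g^{-1}=a-a'$. Composition with smooth functions preserves $H^{s,p}_{\rm loc}\cap L^\infty$ \cite{Ta}, so $g$ has the required regularity. Restrict to a small ball about the origin and rescale.
\end{proof}

\section{Coefficients in Other Sobolev-Type Spaces}

Each of the spaces $W^{s,p}$, $F^{s,p}_r$ and $B^{s,p}_r$ contains $H^{s',p}$ for $s'>s$ and is contained in $H^{s',p}$ for $s'<s$. Since our conditions on $s$ are strict, Theorems \ref{thm:ucp} and \ref{thm:counter} hold with the same threshold in all of these scales, for every value of the fine parameter $r$. We record the consequences for the most commonly used classes.

\begin{corollary}\label{cor:classes}
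Let $g$ be a metric of class $H^{s,p}_{\rm loc}$, with $1<p<\infty$ and $s>n/p$, on a connected manifold of dimension $n\ge3$. Its scalar, conformal, Hodge and Lichnerowicz Laplacians have the unique continuation property in each of the following cases:
\begin{enumerate}
\item $p\le(n+6)/3$, and in particular $p=2$;
\item $n=3$ and $s>1$;
\item $s=2$ and $n\le12$;
\item $s\ge3$.
\end{enumerate}
For each $n\ge13$ and $n/2<p<2(n-3)/3$, there is a metric of class $W^{2,p}$ on a ball whose scalar Laplacian does not have this property.
\end{corollary}
\begin{proof}
We have $s_*\le n/p$ exactly when $p\le(n+6)/3$, and $s_*=1$ when $n=3$. In general $s>n/p$ implies $s_*\le 1+\frac{2(n-3)}{3n}s$, with strict inequality for $n>3$. The right side is at most $s$ if $s\ge3n/(n+6)$, which covers the last two cases. Theorem \ref{thm:ucp} then applies in each coordinate chart. The final statement is Theorem \ref{thm:counter} with $s=2$; the range of $p$ is nonempty exactly when $n\ge13$.
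\end{proof}

\appendix
\section{Sections of Convex Functions}\label{app:select}

We prove Lemma \ref{lem:select}. The argument is a covering argument in the spirit of \cite{Wo}, based on an engulfing property like the one used for the Monge-Amp\`ere equation in \cite{CG}.

\begin{proof}[Proof of Lemma \ref{lem:select}]
For $z\in\R^d$ let $F_z(k)=F(k)-z\cdot k-c_z$, with $c_z$ chosen so that $\min_\cB F_z=0$. Define the convex bodies
\[
G_z=\{k\in\cB:F_z\le h\},\qquad G_z^+=\{k\in\cB:F_z\le(8d+2)h\}.
\]
Then $z\in\partial_hF(k)$ if and only if $k\in G_z$. By convexity, $|G_z^+|\lesssim|G_z|$. Let $\mathcal E_z$ be an ellipsoid with $\mathcal E_z\subseteq G_z\subseteq d\,\mathcal E_z$.

We claim that $G_{z'}\subseteq G_z^+$ if $\frac12\mathcal E_{z'}$ meets $G_z$. Let $k$ be a common point and let $k'\in G_{z'}$. Then $k''=k-(k'-k)/(4d)$ lies in $\mathcal E_{z'}$. The affine function $\lambda=F_z-F_{z'}$ satisfies $\lambda(k)\le h$ and $\lambda(k'')\ge-h$. Hence $\lambda(k')\le(8d+1)h$, and the claim follows.

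Choose a maximal family $z_i$ for which the ellipsoids $\frac12\mathcal E_{z_i}$ are disjoint. Every $G_z$ lies in some $G_{z_i}^+$, and $\sum_i|G_{z_i}^+|\lesssim|\cB|$. Let $c_i+\mathcal E_i$ be the John ellipsoid of $G_{z_i}^+$, with $\mathcal E_i$ centered at zero. Let $\cB'$ be obtained from $\cB$ by removing all the shells
\[
G_{z_i}^+\setminus\big(c_i+(1-\rho)(G_{z_i}^+-c_i)\big).
\]
These have total measure $O(\rho|\cB|)$.

Suppose $k\in\cB'\cap G_z$, and choose $i$ with $G_z\subseteq G_{z_i}^+$. Then $k+\rho\mathcal E_i\subseteq G_{z_i}^+$. For $z'\in\partial_hF(k)$ and $\xi\in\rho\mathcal E_i$,
\[
(z'-z_i)\cdot\xi\le F_{z_i}(k+\xi)-F_{z_i}(k)+h\le(8d+3)h.
\]
So $\partial_hF(k)-z_i$ lies in $Ch/\rho$ times the polar of $\mathcal E_i$, and $|\partial_hF(k)|\lesssim(h/\rho)^d/|G_z|$. Therefore
\[
\int_{\cB'}m(\partial_hF(k))\,|\partial_hF(k)|\,dk=\int_{\R^d}\int_{\cB'\cap G_z}|\partial_hF(k)|\,dk\,dm(z)\lesssim(h/\rho)^dm(\R^d).
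\]
Chebyshev's inequality completes the proof.
\end{proof}

\section{Approximate Solutions}\label{app:beam}

\begin{proof}[Proof of Lemma \ref{lem:beam}]
Evaluate all quantities at $0$, and let
\[
M_1=\nabla^2W-\cC[a,W]\,|Z|^{-2}I,\qquad v=-\tfrac12(\nabla a)(\zeta,\zeta)-M_1Z.
\]
By \eqref{eq:C}, $\re(v\cdot\bar Z)=0$. The vectors $\re Z$ and $\im Z$ are uniformly independent, and this identity is the compatibility condition for a real symmetric matrix $M_2$ with $iM_2Z=v$. Choose such an $M_2$, of bounded size. Then
\[
\Phi=\zeta\cdot y+\tfrac12(M_1+iM_2)(y,y)
\]
satisfies $a(\nabla\Phi,\nabla\Phi)=O(|y|^2)$.

The operator $\partial_Z$ maps homogeneous polynomials of degree $k+1$ onto those of degree $k$, with a uniformly bounded right inverse. So we can add higher-order terms to $\Phi$ to solve $a(\nabla\Phi,\nabla\Phi)=0$ as a formal power series. In the same way we solve
\[
2a(\nabla\Phi,\nabla A_k)+A_k\dv(a\nabla\Phi)=-\dv(a\nabla A_{k-1}),\qquad A_{-1}=0,\quad A_0(0)=1.
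\]
Each Taylor coefficient is bounded uniformly over the family. Borel's lemma, with the same cutoffs for the whole family, gives functions $\Phi(y)$ and $\mathcal A(y,1/\lambda)\sim\sum_k\lambda^{-k}A_k$ that are bounded in $C^\infty$. The function
\[
\lambda^{-2}e^{-\lambda\Phi}\dv\big(a\nabla(e^{\lambda\Phi}\mathcal A)\big)
\]
and all its $y$-derivatives are $O(|y|^M+\lambda^{-M})$ for every $M$.

By the choice of $M_1$, we have $\re\Phi\le W-c\ell|y|^2$ for $|y|\le c\ell$. Let $U=\vartheta(y/(c\ell))\,e^{\lambda\Phi}\mathcal A$, where $\vartheta\in C_c^\infty(B_1)$ equals one on $B_{1/2}$. Terms in which $\vartheta$ is differentiated carry a factor $e^{-c'\lambda\ell^3}$. The others are controlled by $|y|^Me^{-c\lambda\ell|y|^2}\lesssim(\lambda\ell)^{-M/2}$. This gives the two bounds. For $|y|\le\lambda^{-2}$, each of $e^{\lambda\Phi}$, $e^{\lambda W}$ and $\mathcal A$ is $1+O(1/\lambda)$, which gives the formula for $\nabla U$.
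\end{proof}

\begin{thebibliography}{Max06}
\bibitem[ACR25]{ACR} R. Avalos, A. Cogo and A. Royo Abrego, \emph{Conformal Green functions and Yamabe metrics of Sobolev regularity}, arXiv:2507.01674.
\bibitem[AKS62]{AKS} N. Aronszajn, A. Krzywicki and J. Szarski, \emph{A unique continuation theorem for exterior differential forms on Riemannian manifolds}, Ark. Mat. 4 (1962), 417--453.
\bibitem[Al83]{Al} S. Alinhac, \emph{Non-unicit\'e du probl\`eme de Cauchy}, Ann. of Math. 117 (1983), 77--108.
\bibitem[CB04]{CB} Y. Choquet-Bruhat, \emph{Einstein constraints on compact $n$-dimensional manifolds}, Classical Quantum Gravity 21 (2004), S127--S151.
\bibitem[CET24]{CET} P. Caro, S. Ervedoza and L. Thabouti, \emph{Quantitative unique continuation for non-regular perturbations of the Laplacian}, arXiv:2411.19021.
\bibitem[CG96]{CG} L. Caffarelli and C. Guti\'errez, \emph{Real analysis related to the Monge-Amp\`ere equation}, Trans. Amer. Math. Soc. 348 (1996), 1075--1092.
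\bibitem[GL86]{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986), 245--268.
\bibitem[HMT23]{HMT} M. Holst, D. Maxwell and G. Tsogtgerel, \emph{A scaling approach to elliptic theory for geometrically-natural differential operators with Sobolev-type coefficients}, arXiv:2306.15842.
\bibitem[H\"o60]{Ho60} L. H\"ormander, \emph{Differential equations without solutions}, Math. Ann. 140 (1960), 169--173.
\bibitem[H\"o63]{Ho63} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem[H\"o75]{Ho75} L. H\"ormander, \emph{Non-uniqueness for the Cauchy problem}, Lecture Notes in Math. 459, Springer, 1975, 36--72.
\bibitem[Je25]{Je} C. Jeznach, \emph{Elliptic unique continuation below the Lipschitz threshold}, arXiv:2507.23614.
\bibitem[JK85]{JK} D. Jerison and C. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985), 463--494.
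\bibitem[KT01]{KT} H. Koch and D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001), 339--360.
\bibitem[LL13]{LRL} J. Le Rousseau and N. Lerner, \emph{Carleman estimates for anisotropic elliptic operators with jumps at an interface}, Anal. PDE 6 (2013), 1601--1648.
\bibitem[Man98]{Man} N. Mandache, \emph{On a counterexample concerning unique continuation for elliptic equations in divergence form}, Math. Phys. Anal. Geom. 1 (1998), 273--292.
\bibitem[Max05]{Max05} D. Maxwell, \emph{Solutions of the Einstein constraint equations with apparent horizon boundaries}, Comm. Math. Phys. 253 (2005), 561--583.
\bibitem[Max06]{Max06} D. Maxwell, \emph{Rough solutions of the Einstein constraint equations}, J. Reine Angew. Math. 590 (2006), 1--29.
\bibitem[Mi74]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.
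\bibitem[Pl63]{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.
\bibitem[Sc98]{Sch} F. Schulz, \emph{On the unique continuation property of elliptic divergence form equations in the plane}, Math. Z. 228 (1998), 201--206.
\bibitem[Su93]{Sun} Z. Sun, \emph{An inverse boundary value problem for Schr\"odinger operators with vector potentials}, Trans. Amer. Math. Soc. 338 (1993), 953--969.
\bibitem[Ta91]{Ta} M. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.
\bibitem[Wo92]{Wo} T. Wolff, \emph{A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. 2 (1992), 225--284.
\end{thebibliography}

\end{document}
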